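\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Inelastic collisions of solitary waves in FPU lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the collision of two small solitary waves in an FPU lattice whose
potential has a nonzero cubic term. We prove that the collision, head-on or
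overtaking, is inelastic unless the potential agrees with that of the Toda
lattice to infinite order. Among analytic potentials, elastic collisions
therefore characterize the Toda lattice.

For head-on collisions we find the exact order of the energy lost by the
waves. For overtaking collisions we bound the loss from below by detecting a
very long wave emitted backwards. The proofs compare the solution with a Toda
$2$-soliton. A linearized B\"acklund transformation controls the linearized
flow around the $2$-soliton, uniformly in the amplitude and through the
collision.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}
This paper concerns collisions of solitary waves in the Fermi--Pasta--Ulam
(FPU) lattice
\begin{equation}
\label{eq:FPU}
\dot r_n=p_{n+1}-p_n,\qquad \dot p_n=V'(r_n)-V'(r_{n-1}),\qquad n\in\Z.
\end{equation}
Here $r_n$ is the elongation of a spring, $p_n$ is the velocity of a particle
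and $V$ is the potential. With $u=(r,p)$, the equation reads $\dot u=JH'(u)$,
where
$$J(f,g)_n=(g_{n+1}-g_n,\,f_n-f_{n-1}),\qquad
H(u)=\sum_{n\in\Z}\left(\tfrac12p_n^2+V(r_n)\right).$$

Zabusky and Kruskal \cite{ZK} discovered solitons in the KdV approximation of
\eqref{eq:FPU}, where solitary waves emerge unchanged from their collisions.
The same happens in the lattice itself for Toda's potential
$V_0(r)=e^r-1-r$ (see \cite{To}). Solitary waves exist for a large class of
other potentials \cite{FW}, and the small ones are stable
\cite{FP1,FP2,Mi1}. Our purpose is to decide for which potentials these waves
are true solitons.

Any smooth potential with $V''(0)>0$ and $V'''(0)\ne0$ can be normalized so that
\begin{equation}
V\in C^\infty,\quad V(0)=V'(0)=0,\quad V''(0)=V'''(0)=1. \tag{H1}
\end{equation}
Small $l^2$ solutions are then global, by conservation of $H$. We assume that
$V$ has contact of finite order with $V_0$:
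\begin{equation}
W(r):=V'(r)-V_0'(r)=br^m+O(r^{m+1})
\quad\text{with $b\ne0$ and an integer $m\ge3$.} \tag{H2}
\end{equation}
For the $\alpha$-FPU lattice $V=\frac12r^2+\frac16r^3$ we have $m=3$ and
$b=-\frac16$.

We fix $k_1,k_2>0$ and distinguish overtaking and counter-propagating
(head-on) waves:
\begin{align}
&c_1=1+\tfrac16k_1^2\eps^2,\quad c_2=1+\tfrac16k_2^2\eps^2,\quad k_1<k_2,
\tag{O}\\
&c_1=-1-\tfrac16k_1^2\eps^2,\quad c_2=1+\tfrac16k_2^2\eps^2. \tag{C}
\end{align}
The following results are known under (H1) for small $\eps>0$. We write
$\|\cdot\|$ for the $l^2$ norm.
\begin{itemize}
\item[(P1)] (\cite{FP1,FP2}, in the form stated in \cite[Section 1]{Mi3}.)
For $c=\pm(1+\eps^2/6)$ there is a solitary wave $u_c(n-ct)$, $u_c=(r_c,p_c)$,
with $r_c=r_{-c}$ even and $p_c(x)=-c^{-1}\int_{x-1}^xV'(r_c)$.
For $0\le\theta<2$,
$$\sum_{j=0}^2\eps^j\left\|\cosh(\theta y)\,\pd_\eps^j
\left(\eps^{-2}r_c(y/\eps)-\sech^2y\right)\right\|_{H^5}=O(\eps^2).$$
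\item[(P2)] (\cite{Mi1}.) A solution that starts sufficiently close in $l^2$
to $\{u_c(\cdot-x):x\in\R\}$ stays in any prescribed neighborhood of this set.
\item[(P3)] (\cite{Mi2}, after reversing space and time.) In case (O), for
given $x_1^-,x_2^-\in\R$, exactly one solution of \eqref{eq:FPU} satisfies
\begin{equation}
\label{eq:in}
\lim_{t\to-\infty}\Big\|u(t)-\sum_{j=1}^2u_{c_j}(\cdot-c_jt-x_j^-)\Big\|=0.
\end{equation}
\item[(P4)] (\cite[Theorem 1.1 and Lemmas 4.1, 4.2]{Mi3}.) In case (O), let
$\|u(0)-\sum_ju_{c_j}(\cdot-y_j)\|\le\eps^3$ and
$\eps(y_2-y_1)\ge|\log\eps|^{3/2}$. There are $C^1$ functions $x_j$ with
$x_j(0)=y_j$ such that
$$\sup_{t\ge0}\Big(\Big\|u(t)-\sum_ju_{c_j}(\cdot-x_j(t))\Big\|
+\sum_j|\dot x_j(t)-c_j|\Big)=o(\eps^2)\quad\text{as $\eps\to0$.}$$
As $t\to\infty$, $\dot x_j(t)$ has a limit $c_j^+$, and
$u(t)-\sum_ju_{c_j^+}(\cdot-x_j(t))\to0$ in $l^2(n\ge c_*t)$ for some
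$c_*<(1+c_1)/2$.
\end{itemize}

The main result describes the solution \eqref{eq:in} after the collision.
\begin{theorem}
\label{thm:1}
Assume \textup{(H1)}, \textup{(H2)} and either \textup{(O)} or \textup{(C)}.
There are $\eps_0,C>0$, depending only on $V,k_1,k_2$, with the following
property. For $0<\eps<\eps_0$ and $x_1^-,x_2^-\in\R$, there is a unique
solution $u$ of \eqref{eq:FPU} satisfying \eqref{eq:in}. There are speeds
$c_j^+=c_j+o(\eps^2)$ and positions $x_j(t)$ with $x_j(t)/t\to c_j^+$ such that
\begin{equation}
\label{eq:out}
\lim_{t\to\infty}\|u(t)-u_{c_j^+}(\cdot-x_j(t))\|_{l^2(|n-x_j(t)|\le K)}=0
\quad\text{for $j=1,2$ and all $K>0$.}
\end{equation}
The energy loss $\Delta=\sum_j\big(H(u_{c_j})-H(u_{c_j^+})\big)$ satisfies
\begin{align}
\label{eq:lossO}
&\Delta\ge C^{-1}\eps^{4m+1} &&\text{in case \textup{(O)},}\\
\label{eq:lossC}
&C^{-1}\eps^{4m-1}\le\Delta\le C\eps^{4m-1} &&\text{in case \textup{(C)}.}
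\end{align}
\end{theorem}

Call the collision \emph{elastic} if
$\|u(t)-\sum_ju_{c_j}(\cdot-y_j(t))\|\to0$ as $t\to\infty$ for some functions
$y_j$. By \eqref{eq:out}, this forces $c_j^+=c_j$ and hence $\Delta=0$.
An analytic potential satisfying (H1) either satisfies (H2) or equals $V_0$
near $0$. This gives the following rigidity result.
\begin{corollary}
\label{cor:toda}
Let $V$ be real analytic and satisfy \textup{(H1)}. Suppose that, for one pair
$k_1,k_2$ and in one of the cases \textup{(O)}, \textup{(C)}, there are elastic
collisions for a sequence $\eps\to0$. Then $V$ is the Toda potential.
\end{corollary}

\begin{remark}
In the $\alpha$-FPU lattice, a head-on collision leaves radiation whose $l^2$
norm is exactly of order $\eps^{11/2}$. Hoffman and Wayne \cite{HW1} bounded the
effect of this collision from above by $O(\eps^{7/2})$, and in \cite{HW2} they
constructed counter-propagating asymptotic $2$-soliton states. We know of no
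earlier lower bound for either type of collision.
\end{remark}
\begin{remark}
The bound \eqref{eq:lossO} counts only a wave that is emitted backwards, of
height $\eps^{2m+2}$ and length $\eps^{-3}$. We do not claim that it gives the
order of the total loss. This wave is not described by normal forms for
unidirectional motion, which are integrable to high order for some potentials
other than $V_0$ (see \cite{GPR}). It corresponds to the four-phonon resonance
known in the kinetic theory of the chain \cite{LS}.
\end{remark}

Martel and Merle \cite{MM1,MM2} proved inelasticity for the quartic gKdV
equation when the solitons have very different or nearly equal sizes. For
solitons of very different sizes, the BBM equation was treated in \cite{MMM},
and Mu\~noz \cite{Mu} showed that only the integrable gKdV nonlinearities allow
elastic collisions of small solitons. From these works we take the plan of
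computing a defect and propagating it by stability and monotonicity. In our
setting the ratio $k_1/k_2$ is not a small parameter, and the defect may be of
arbitrarily high order in $\eps$.

We therefore expand around an exact Toda $2$-soliton. The use of the Toda
lattice as a reference system for FPU goes back to \cite{FFM}, and \cite{HW3}
applied it to the stability of one solitary wave. What we need is an estimate
of the linearized flow that is uniform in $\eps$ and holds during the collision.

We obtain it from the idea of Mizumachi's work \cite{Mi3} on the stability of
FPU $N$-solitons. He removes the solitons of KdV one at a time by linearized
B\"acklund transformations. These are bounded independently of the positions of
the solitons because their kernels are comparable to ratios of $\sech^2$
functions. The linearized flow thus inherits the properties of the free flow,
including decay in norms weighted in the direction of motion. For the Toda
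lattice, linearized B\"acklund transformations were used in \cite{MP,BHW,HW3}
to prove such weighted decay. We use the weighted decay after a head-on
collision, and we also need the following unweighted bound.

\begin{theorem}
\label{thm:lin}
Let $u^0=(r^0,p^0)$ be a $2$-soliton of the Toda lattice with speeds
\textup{(O)} or \textup{(C)}. Let $S(t,s)$ be the evolution operator of
\begin{equation}
\label{eq:lin}
\dot w=J(e^{r^0}\rho,\pi),\qquad w=(\rho,\pi).
\end{equation}
For small $\eps$ and all $t,s\in\R$,
$$\|S(t,s)w\|\le C(1+\eps^3|t-s|)^4\|w\|,$$
where $C$ depends only on $k_1$ and $k_2$.
\end{theorem}
The linearized FPU and Toda equations differ by an operator of norm
$O(\eps^4)$. On the time scale $\eps^{-3}$ of Theorem \ref{thm:lin}, this is a
regular perturbation.

The paper is organized as follows. Section \ref{sec:comp} constructs the
solution \eqref{eq:in} and compares it with a Toda $2$-soliton. Section
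\ref{sec:energy} contains the energy identities and the proof of uniqueness.
Sections \ref{sec:O} and \ref{sec:C} prove Theorem \ref{thm:1} in the two cases,
assuming the linear estimates. These are proved in Section \ref{sec:backlund}.
Two computations are left to the appendices.

We close with some notation. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$
are independent of $\eps$, $t$ and $x_j^-$, and $\gamma$ denotes a small
positive constant of the same kind. We write $\tilde O(f)$ for
$O(|\log\eps|^Cf)$, and call a quantity \emph{negligible} if it is $O(\eps^K)$
for every $K$. A superscript $0$ refers to the Toda lattice. Functions of
$x\in\R$ are regarded as sequences by restriction to $\Z$. The
\emph{reflection} $(r_n,p_n)\mapsto(r_{-n-1},-p_{-n})$ preserves \eqref{eq:FPU}
and reverses the direction of solitary waves.

\section{Comparison with a Toda $2$-soliton}
\label{sec:comp}
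After translating $t$ and $n$, we may assume $x_1^-=x_2^-=x_0\in[0,1)$. Put
\begin{gather*}
a=\tfrac14\min(k_1,k_2),\qquad \sigma=\tfrac12\big(1+\min(|c_1|,|c_2|)\big),\\
X_j=\eps(x-c_jt-x_0),\qquad e_j=e^{-2a|X_j|},\qquad
\varphi_j(X)=k_j^2\sech^2k_jX .
\end{gather*}
Let $U_j=(r_j,p_j)=u_{c_j}(x-c_jt-x_0)$, and let $U_j^0$ be the Toda soliton
with the same speed and position. By Claim \ref{cl:size},
$r_j-r_j^0=\eps^{2m-2}\chi_j(X_j)$, where $\chi_j$ and its first three
derivatives are $O(e^{-2a|X|})$.

The Toda solitons have the form (see \cite{To} or Section \ref{sec:backlund})
$$u[\tau]=\left(\log\frac{\tau(x+1)\tau(x-1)}{\tau(x)^2},\
\pd_t\log\frac{\tau(x)}{\tau(x-1)}\right).$$
Define $\kappa_j=\eps k_j+O(\eps^3)$ by $\sinh\kappa_j=|c_j|\kappa_j$, and set
$z_j=\sgn(c_j)e^{\kappa_j}$ and $F_j=e^{-2\kappa_jX_j/\eps}$. Then
$U_j^0=u[1+F_j]$. The $2$-soliton with these incoming waves is $u^0=u[\tau]$,
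where
\begin{equation}
\label{eq:tau}
\tau=1+F_1+A^{-1}F_2+F_1F_2,\qquad
A=\left(\frac{z_2-z_1}{z_1z_2-1}\right)^2\in(0,1).
\end{equation}
Its phase shifts are $\delta_1=(2\kappa_1)^{-1}\log A$ and
$\delta_2=-(2\kappa_2)^{-1}\log A$. In case (O), $A$ tends to
$A_0=(k_2-k_1)^2/(k_2+k_1)^2$. In case (C),
$\log A=-\kappa_1\kappa_2+O(\eps^4)$, so that
\begin{equation}
\label{eq:shift}
\delta_1=-\tfrac12\eps k_2+O(\eps^3),\qquad
\delta_2=\tfrac12\eps k_1+O(\eps^3).
\end{equation}

\begin{lemma}
\label{lem:toda}
\begin{enumerate}
\item The derivatives of $\log\tau$ of order $i\ge2$ are $O(\eps^i(e_1+e_2))$,
and $Q:=\pd_x\log\tau=O(\eps)$.
\item For $t\le0$ and $i=0,1$,
$|\pd_x^i(u^0-U_1^0-U_2^0)|\lesssim\eps^{2+i}e_1e_2$. The same holds for
$t\ge0$ with $U_j^0(t,x-\delta_j)$ in place of $U_j^0$.
\item In case \textup{(O)}, each of $r^0$, $-p^0$ and $-Q_t$ equals
$Q_x+O(\eps^3(e_1+e_2))$.
\item In case \textup{(C)}, $r^0=r_1^0+r_2^0+O(\eps^4(e_1+e_2))$ for all $t$.
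\end{enumerate}
\end{lemma}
\begin{proof}
With $G_j=F_j/(1+F_j)$ we have
$$\tau=(1+F_1)(1+F_2)\left\{1+(A^{-1}-1)(1-G_1)G_2\right\}.$$
The derivatives of $G_j$ of order $i\ge1$ are $O(\eps^iG_j(1-G_j))$. This gives
(1), and also (4) because $A^{-1}-1=O(\eps^2)$ in case (C). For $t\le0$ we have
$X_1\le X_2$, hence $(1-G_1)G_2\lesssim e_1e_2$. This proves (2) for $t\le0$.
For $t\ge0$ use $\tau=(1+AF_1)(1+A^{-1}F_2)+(1-A)F_1$ in the same way. Finally,
(3) follows from Taylor's formula and $(\pd_t+\pd_x)X_j=O(\eps^3)$.
\end{proof}

We next record an elementary linear estimate. Let $\dot w=J(q\rho,\pi)$ with
$q=q_n(t)>0$, and put
$N^2=\sum_n(e^{2\alpha(n+1/2)}q_n\rho_n^2+e^{2\alpha n}\pi_n^2)$.
Summation by parts and the Cauchy--Schwarz inequality give
\begin{equation}
\label{eq:crude}
|\dot N|\le\left(2|\sinh\tfrac\alpha2|\sup\sqrt q
+\tfrac12\sup|\dot q/q|\right)N.
\end{equation}
In particular $e^{tJ}$ is unitary. Since
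$a\eps\sigma-2\sinh(a\eps/2)\ge\gamma\eps^3$, we also have
\begin{equation}
\label{eq:free}
\|e^{a\eps(n-ct)}e^{tJ}w\|\lesssim e^{-\gamma\eps^3t}\|e^{a\eps n}w\|
\quad\text{for $t\ge0$ and $c\ge\sigma$.}
\end{equation}

We look for the solution in the form
$$u=u^{\rm ap}+v,\qquad u^{\rm ap}=u^0+\sum_j(U_j-U_j^0).$$
Then \eqref{eq:FPU} becomes
\begin{gather}
\label{eq:v}
\dot v=J\big(H'(u^{\rm ap}+v)-H'(u^{\rm ap})\big)+J(R,0),\\
R=V'(r^{\rm ap})-V_0'(r^0)-\sum_j\big(V'(r_j)-V_0'(r_j^0)\big).\notag
\end{gather}
Writing $d_j=r_j-r_j^0$, we have
$$R=W(r^{\rm ap})-W(r_1)-W(r_2)+\sum_j(e^{r^0}-e^{r_j^0})(e^{d_j}-1)
+e^{r^0}(e^{d_1}-1)(e^{d_2}-1).$$
Lemma \ref{lem:toda}(2) therefore yields
\begin{equation}
\label{eq:R1}
|R|+\eps^{-1}|\pd_xR|\lesssim\eps^{2m}e_1e_2\quad\text{for $t\le0$.}
\end{equation}
In case (C), Lemma \ref{lem:toda}(4), (P1) and $m\ge3$ give, for all $t$,
\begin{gather}
\label{eq:R2}
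R=\eps^{2m}R_0(X_1,X_2)+O(\eps^{2m+2}(e_1+e_2)),\\
R_0=b\{(\varphi_1+\varphi_2)^m-\varphi_1^m-\varphi_2^m\}
+\varphi_1\chi_2+\varphi_2\chi_1,\notag
\end{gather}
where $\varphi_j$ and $\chi_j$ are evaluated at $X_j$.

\begin{lemma}
\label{lem:exist}
For small $\eps$ there is a solution of \eqref{eq:FPU} and \eqref{eq:in} with
the following bounds.
\begin{enumerate}
\item In case \textup{(O)}, let $T=\eps^{-3}|\log\eps|^2$. Then
$$\|v(t)\|\lesssim\eps^{2m-\frac52}e^{\gamma\eps^3t}\quad(t\le0),\qquad
\|u(t)-u^0(t)\|=\tilde O(\eps^{2m-\frac52})\quad(t\le T).$$
\item In case \textup{(C)}, let $T_1=\eps^{-3/2}$, $h=\eps^{2m-\frac12}$ and
$\omega=1+e^{aX_2}+e^{-aX_1}$. Then
$$\|\omega v(t)\|\lesssim he^{\gamma\eps\min(t,0)}\quad(t\le T_1).$$
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write \eqref{eq:v} as \eqref{eq:lin} with the source $J(R,0)+f(v)$. Since
$V''(r^{\rm ap})-e^{r^0}=O(\eps^4)$, the map $f$ vanishes at $0$ and has
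Lipschitz constant $O(\eps^4+\delta)$ on the ball of radius $\delta$ in $l^2$.
By \eqref{eq:R1}, $\|J(R,0)\|\lesssim\eps^{2m+\frac12}e^{\gamma\eps^3t}$ for
$t\le0$. By Theorem \ref{thm:lin}, the operator
$g\mapsto\int_{-\infty}^tS(t,s)g(s)ds$ has norm $O(\eps^{-3})$ for the norm
$\sup_{t\le0}e^{-\gamma\eps^3t}\|g(t)\|$. As $2m-\frac52\ge\frac72$, the
integral equation is a contraction on a ball of radius $C\eps^{2m-\frac52}$.
This proves both bounds for $t\le0$.

For $t\ge0$, the difference $d=u-u^0$ solves \eqref{eq:lin} with a source
$J(W(r^0),0)+O((\eps^4+\|d\|)\|d\|)$, and
$\|J(W(r^0),0)\|\lesssim\eps^{2m+\frac12}$. Thus, for $t\le T$, the quantity
$D=\sup_{[0,t]}\|d\|$ satisfies
$$D\lesssim|\log\eps|^{10}\big(\eps^{2m-\frac52}+\eps D+\eps^{-3}D^2\big).$$
A continuity argument gives the result.

(2) Now regard \eqref{eq:v} as a perturbation of $\dot v=Jv$ by $J(R,0)$ and by
a term with Lipschitz constant $O(\eps^2+\|v\|)$ in the norm $\|\omega\cdot\|$.
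By \eqref{eq:free} and reflection,
$\|\omega(t)e^{(t-s)J}w\|\lesssim\|\omega(s)w\|$ for $t\ge s$. We have
$\|\omega e_1e_2\|\lesssim\eps^{-1/2}e^{-\gamma\eps|t|}$ for all $t$, and
$\|\omega e_j\|\lesssim\eps^{-1/2}$ for $t\ge0$. Hence \eqref{eq:R1} and
\eqref{eq:R2} give
$$\|\omega J(R,0)\|\lesssim\eps he^{-\gamma\eps|t|}+\eps^2h\,1_{t\ge0}.$$
The contraction principle in the norm
$\sup_{t\le0}e^{-\gamma\eps t}\|\omega v\|$ proves the bound for $t\le0$.
Gronwall's inequality extends it to $T_1$, because $\eps^2T_1\ll1$.
\end{proof}

\section{Energy identities and uniqueness}
\label{sec:energy}
For a bounded smooth weight $G(t,x)$, let
$$E_G(u)=\sum_n\left\{\tfrac12G(n)p_n^2+G(n+\tfrac12)V(r_n)\right\}.$$
Along a solution of \eqref{eq:FPU},
\begin{equation}
\label{eq:EG}
\frac{d}{dt}E_G(u)=E_{G_t}(u)-\sum_nV'(r_n)
\left\{\big(G(n+\tfrac12)-G(n)\big)p_n+\big(G(n+1)-G(n+\tfrac12)\big)p_{n+1}
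\right\}.
\end{equation}
The next lemma is a variant of the virial estimates in \cite{Mi1,Mi3}. It says
that the energy behind a supersonic line is almost nondecreasing.

\begin{lemma}
\label{lem:mono}
Let $\Psi(x)=(1+e^{a\eps x})^{-1}$, $y\in\R$ and $G=\Psi(x-\sigma t-y)$. There
is $\delta>0$ such that, for small $\eps$, every solution with
$\|u\|\lesssim\eps^{3/2}$ satisfies
$$\frac{d}{dt}E_G(u)\ge-e^{-a\eps\dist(\sigma t+y,\,Z(t))},\qquad
Z(t)=\{n:|r_n(t)|>\delta\eps^2\}.$$
\end{lemma}
\begin{proof}
We have $|\Psi(x+\frac12)-\Psi(x)|=\frac\vartheta2|\Psi'(x)\Psi'(x+\frac12)|^{1/2}$,
where $\vartheta=\frac4{a\eps}\sinh\frac{a\eps}4\le\sigma-\gamma\eps^2$.
By \eqref{eq:EG},
$$\frac{d}{dt}E_G(u)\ge\sum_n|G_x(n+\tfrac12)|
\left\{\sigma V(r_n)-\tfrac\vartheta2V'(r_n)^2\right\}.$$
Since $\frac12V'(r)^2=V(r)(1+O(r))$, the terms with $n\notin Z(t)$ are
nonnegative if $\delta$ is small. For the other terms use
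$|\Psi'(x)|\le a\eps e^{-a\eps|x|}$.
\end{proof}

\begin{lemma}
\label{lem:unique}
The solution of Lemma \ref{lem:exist} is the only one that satisfies
\eqref{eq:in}.
\end{lemma}
\begin{proof}
Case (O) is (P3). Let $u$ satisfy \eqref{eq:in} in case (C), so that
$H(u)=H(u_{c_1})+H(u_{c_2})$. In this proof the constants in $O(\cdot)$ may
depend on $\eps$.

Take $t$ very negative. Apply Lemma \ref{lem:mono} on $(-\infty,t]$ to the line
that passes through $t/2$ at time $t$. At time $s\le t$ its distance from $Z(s)$
is at least $|t|/3+\gamma\eps^2(t-s)$, and $E_G(u(s))\to H(u_{c_2})$ as
$s\to-\infty$. Hence
$$E_{\Psi(x-t/2)}(u(t))\ge H(u_{c_2})-O(e^{\gamma\eps t}).$$
By reflection, $E_{\Psi(-x-t/2)}(u(t))\ge H(u_{c_1})-O(e^{\gamma\eps t})$.
The remaining weight $1-\Psi(x-t/2)-\Psi(-x-t/2)$ is nonnegative, and it is
close to $1$ near $x=0$. Therefore $u_n(t)=O(e^{\gamma\eps t})$ for $|n|\le1$.

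Consequently $1_{n<0}u$ solves \eqref{eq:FPU} up to an error
$O(e^{\gamma\eps t})$. For very negative $t$, the Lipschitz constant of
$J(H'(u)-u)$ near this function is at most $C\eps^2\ll\gamma\eps$, with $C$
independent of $\eps$. A contraction from $t=-\infty$ with the group $e^{tJ}$
gives an exact solution $\tilde u=1_{n<0}u+O(e^{\gamma\eps t})$. We have
$\|\tilde u-U_2\|\to0$ as $t\to-\infty$. Applying (P2) from arbitrarily early
times, we see that $\tilde u$ is a translate of $U_2$, and so $\tilde u=U_2$.
The same argument applies to $1_{n\ge0}u$. Thus
$\|u-U_1-U_2\|=O(e^{\gamma\eps t})$, and the same contraction estimate shows
that two such solutions coincide.
\end{proof}

We shall also use the relative energy
$$\cE(u,U)=H(u)-H(U)-\la H'(U),u-U\ra,$$
which is comparable to $\|u-U\|^2$ for small $u$ and $U$. Its gradient in $U$ is
$-H''(U)(u-U)$, so $\sqrt{\cE}$ is Lipschitz continuous in $U$. If $u$ solves
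\eqref{eq:FPU} and $\dot U=JH'(U)-f$, then $J^*=-J$ gives
\begin{equation}
\label{eq:rel}
\frac{d\cE}{dt}=\la\dot U,H'(u)-H'(U)-H''(U)(u-U)\ra+\la f,H'(u)-H'(U)\ra.
\end{equation}

\section{Proof of Theorem \ref{thm:1} for overtaking waves}
\label{sec:O}
Assume (O), and put $s=\eps^3t$ and $y=\eps(x-t)$. As $\eps\to0$,
$\eps^{-2}r^0$ converges to the KdV $2$-soliton
\begin{equation}
\label{eq:kdv}
\varphi(s,y)=\pd_y^2\log\big(1+f_1+A_0^{-1}f_2+f_1f_2\big),\qquad
f_j=e^{-2k_j(y-k_j^2s/6)}.
\end{equation}
For bounded $s$ the convergence is uniform, with an exponential majorant in $y$.
Let
$$\Theta(s)=\int_\R\varphi(s,y)^m\,dy.$$
This function is not constant, by Claim \ref{cl:Theta}. We show that its
derivative is the profile of a wave that travels to the left.

\begin{lemma}
\label{lem:back}
Let $\phi\in C_0^\infty(\R)$ and $T=\eps^{-3}|\log\eps|^2$. As $\eps\to0$,
$$\sqrt2\,\|\phi\|_{L^2}\,\eps^{-2m-\frac12}\|u(T)\|_{l^2(n<0)}
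\ge\frac{|b|}2\left|\int_\R\phi(2s)\Theta'(s)\,ds\right|-o(1).$$
\end{lemma}
\begin{proof}
Let $d=(\rho,\pi)=u-u^0$, so that $\|d\|=\tilde O(\eps^{2m-\frac52})$ on
$[-T,T]$. Set
$$\Phi=\phi(\eps^3(x+t)),\qquad G=\Phi-\tfrac14\Phi_xQ,\qquad
I_G(d)=\sum_n\left\{G(n+\tfrac12)\rho_n+G(n)\pi_n\right\}.$$
The wave that we are looking for is much smaller than $d$. To cancel the
contribution of $d$ near the solitons, we use the functional
$$\mathcal A(t)=I_G(d)+\tfrac14\big(E_\Phi(u)-E^0_\Phi(u^0)\big).$$

We have $\dot d=J(\rho+f,\pi)$ with
$$f=V'(r)-V_0'(r^0)-\rho=r^0\rho+W(r^0)+O\big((r^0)^2|\rho|+\rho^2\big).$$
Therefore
$$\frac{d}{dt}I_G(d)=I_{G_t}(d)-\sum_n\big(G(n+\tfrac12)-G(n-\tfrac12)\big)\pi_n
-\sum_n\big(G(n+1)-G(n)\big)(\rho_n+f_n).$$
By Lemma \ref{lem:toda}(1), the centered differences of $G$ differ from $G_x$
by $O(\eps^{13/2})$ in $l^2$, and from $\Phi_x(n)$ by $O(\eps^5)$ in
$l^\infty$. By Lemma \ref{lem:toda}(3),
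$$G_t-G_x=-\tfrac14\Phi_x(Q_t-Q_x)=\tfrac12\Phi_xr^0+O(\eps^6(e_1+e_2)).$$
A bounded shift of the argument changes $\Phi_xu^0$ by $O(\eps^{11/2})$ in
$l^2$. Using also $\Phi_x=O(\eps^3)$,
$\|f\|_{l^1}=\tilde O(\eps^{2m-1})$ and $\|d\|^2=\tilde O(\eps^{2m+1})$, we obtain
\begin{equation}
\label{eq:dI}
\frac{d}{dt}I_G(d)=-\sum_n\Phi_x\left\{W(r^0)+\tfrac12r^0(\rho-\pi)\right\}
+\tilde O(\eps^{2m+3}).
\end{equation}

Next subtract the identities \eqref{eq:EG} for $u$ and $u^0$, with the weight
$\Phi$. Every term carries a factor $O(\eps^3)$. Apart from the terms bilinear
in $(u^0,d)$, the difference is bounded by
$$C\eps^3\left(\|u^0\|_{l^{m+1}}^{m+1}+\|u^0\|_{l^\infty}\|u^0\|\|d\|
+\|d\|^2\right)=\tilde O(\eps^{2m+4}).$$
In the bilinear terms we move the shifts onto the smooth factors and use
$\|r^0+p^0\|\lesssim\eps^{5/2}$. This gives
\begin{equation}
\label{eq:dE}
\begin{split}
\frac{d}{dt}\big(E_\Phi(u)-E_\Phi^0(u^0)\big)
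&=\sum_n\Phi_x(r^0-p^0)(\rho-\pi)+\tilde O(\eps^{2m+3})\\
&=2\sum_n\Phi_xr^0(\rho-\pi)+\tilde O(\eps^{2m+3}).
\end{split}
\end{equation}
By \eqref{eq:dI} and \eqref{eq:dE},
$\dot{\mathcal A}=-\sum_n\Phi_xW(r^0)+\tilde O(\eps^{2m+3})$.

We have $\Phi_x=\eps^3\phi'(2s+\eps^2y)$. For $s$ outside a fixed bounded
interval, the support of $\Phi$ is at distance $\gtrsim\eps^{-3}$ from the
solitons, and the sum is negligible. On that interval we use \eqref{eq:kdv}.
It follows that
$$\eps^{1-2m}\big(\mathcal A(T)-\mathcal A(-T)\big)\longrightarrow
-b\int_\R\phi'(2s)\Theta(s)\,ds=\frac b2\int_\R\phi(2s)\Theta'(s)\,ds.$$

At $t=\pm T$, the functions $u^0$ and $u^{\rm ap}$ are negligible on the support
of $\Phi$. By Lemma \ref{lem:exist}, $v(-T)$ is negligible too, and hence so is
$\mathcal A(-T)$. At $t=T$ the support lies in $\{x<-T/2\}$, so that
$$|\mathcal A(T)|\le(\sqrt2+o(1))\,\eps^{-\frac32}\|\phi\|_{L^2}
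\|u(T)\|_{l^2(n<0)}+\tilde O(\eps^{2m+1}).$$
The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1} in case \textup{(O)}]
Existence and uniqueness were proved in Lemmas \ref{lem:exist} and
\ref{lem:unique}. Let $y_j=c_jT+x_0+\delta_j$. By Lemmas \ref{lem:toda}(2) and
\ref{lem:exist} and Claim \ref{cl:size},
$$\Big\|u(T)-\sum_ju_{c_j}(\cdot-y_j)\Big\|=\tilde O(\eps^{7/2}),\qquad
\eps(y_2-y_1)\asymp|\log\eps|^2.$$
Thus (P4) applies from time $T$ on, and it gives \eqref{eq:out}. It also shows
that $Z(t)$ lies within distance $O(1/\eps)$ of $\{x_1(t),x_2(t)\}$. Hence
$\dist(\sigma t,Z(t))\ge\gamma\eps^2t$ for $t\ge T$.

Take $G=\Psi(x-\sigma t)$. By Lemma \ref{lem:mono}, for all $t\ge T$,
$$E_G(u(t))\ge\left(\tfrac12-o(1)\right)\|u(T)\|^2_{l^2(n<0)}
-C\eps^{-3}e^{-\gamma|\log\eps|^2}.$$
Since $c_*<\sigma<c_j^+$, (P4) implies $H(u)-E_G(u(t))\to\sum_jH(u_{c_j^+})$.
In other words, $E_G(u(t))\to\Delta$. Optimizing over $\phi$ in Lemma
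\ref{lem:back}, we conclude that, uniformly in $x_0$,
$$\liminf_{\eps\to0}\eps^{-4m-1}\Delta\ge\frac{b^2}{32}\int_\R\Theta'(s)^2\,ds>0.$$
This proves \eqref{eq:lossO}.
\end{proof}

\section{Proof of Theorem \ref{thm:1} for counter-propagating waves}
\label{sec:C}
Assume (C), and recall that $h=\eps^{2m-\frac12}$ and $T_1=\eps^{-3/2}$. The
collision is now too brief for dispersion to act. Its effect is a phase shift
that varies across each wave, as in the formal theory of Su and Mirie \cite{SM}
for water waves.

\begin{lemma}
\label{lem:defect}
Let $v_*=u(T_1)-\sum_jU_j(T_1,\cdot-\delta_j)$. Then
$\|\omega(T_1)v_*\|\lesssim h$ and, in $l^2$,
$$v_*=\eps^{2m}\left\{(P_1\circ\varphi_1)'(X_1)\,(1,1)
+(P_2\circ\varphi_2)'(X_2)\,(1,-1)\right\}+O(\eps^{1/2}h).$$
Here $P_1$ and $P_2$ are polynomials of degree $m-1\ge2$, with leading
coefficients $\frac12bmk_2$ and $-\frac12bmk_1$. Their coefficients are bounded,
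and only the linear ones depend on $\eps$.
\end{lemma}
\begin{proof}
Define $\bar v=(\bar\rho,\bar\pi)$ by
\begin{align*}
\bar\rho-\bar\pi&=-\tfrac12\eps^{2m}
\Big(R_0+\pd_{X_2}\int_{-\infty}^{X_1}R_0(X,X_2)\,dX\Big),\\
\bar\rho+\bar\pi&=-\tfrac12\eps^{2m}
\Big(R_0-\pd_{X_1}\int_{X_2}^\infty R_0(X_1,X)\,dX\Big).
\end{align*}
Up to terms of order $\eps^3$, we have $\pd_t+\pd_x=2\eps\pd_{X_1}$ and
$\pd_t-\pd_x=-2\eps\pd_{X_2}$. Taylor's formula and \eqref{eq:R2} therefore give
$$\pd_t\bar v=J\bar v+J(R,0)+O(\eps^{2m+2}(e_1+e_2)).$$
By \eqref{eq:v} and Lemma \ref{lem:exist},
$\|(\pd_t-J)(v-\bar v)\|\lesssim\eps^2h$ on $[-T_1,T_1]$. Both $v$ and $\bar v$
are negligible at $-T_1$. Hence $\|v(T_1)-\bar v(T_1)\|\lesssim\eps^{1/2}h$.

At $t=T_1$ we have $X_1-X_2\ge2\eps^{-1/2}$. Up to a negligible error,
$$\bar v=\tfrac14\eps^{2m}\Big\{(1,1)\,\pd_{X_1}\!\int_\R R_0\,dX_2
-(1,-1)\,\pd_{X_2}\!\int_\R R_0\,dX_1\Big\}.$$
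Since $\int\varphi_1=2k_1$,
$$\int_\R R_0\,dX_1=b\sum_{i=1}^{m-1}\binom mi\varphi_2^i\int\varphi_1^{m-i}
+\varphi_2\int\chi_1+2k_1\chi_2=:-4P_2(\varphi_2)+2k_1\chi_2.$$
The last term contributes $-\frac12k_1\eps^{2m}\chi_2'(X_2)(1,-1)$ to $\bar v$.
By \eqref{eq:shift} and the formula for $p_c$ in (P1), this contribution equals
$$(U_2-U_2^0)(T_1,x-\delta_2)-(U_2-U_2^0)(T_1,x)+O(\eps^{2m+1}e_2).$$
The computation for the other wave is the same. By Lemma \ref{lem:toda}(2),
these two contributions turn $u^{\rm ap}(T_1)$ into
$\sum_jU_j(T_1,\cdot-\delta_j)$, up to an admissible error. This proves the
expansion. The weighted bound follows from Lemma \ref{lem:exist}, because
$v_*-v(T_1)=O(\eps^{2m}(e_1+e_2)+\eps^2e_1e_2)$.
\end{proof}

To follow the defect for all later times we need weighted decay around one
soliton. Estimates of this type appear in \cite{FP2,MP,HW3}. The form below is
proved in Section \ref{sec:backlund}.

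\begin{lemma}
\label{lem:decay}
Let $|c-c_2|\le\eps^3$, $x(t)=ct+x(0)$ and
$\|w\|_t=\|e^{a\eps(n-x(t))}w\|$. Let $w(t)\in l^2$ solve \eqref{eq:lin} with
$u^0=u_c^0(\cdot-x(t))$, and let $L\ge1$. For $0\le t\le L\eps^{-3}$ we have
$\|w(t)\|_t\le C_L\|w(0)\|_0$ and
\begin{gather*}
w(t)=(\lambda\,\pd_xu_c^0+\lambda'\pd_cu_c^0)(\cdot-x(t))+\tilde w,\\
\eps^{\frac52}|\lambda|+\eps^{-\frac12}|\lambda'|\le C_L\|w(0)\|_0,\qquad
\|\tilde w\|_t\le Ce^{-\gamma\eps^3t}\|w(0)\|_0.
\end{gather*}
The constants $C$ and $\gamma$ do not depend on $L$.
\end{lemma}

We call parameters $(\tilde c_j,\tilde x_j)_{j=1,2}$ \emph{admissible} if
$|\tilde c_j-c_j|\le\eps^3$ and $D:=\tilde x_2-\tilde x_1\ge\eps^{-3/2}$. Given
such parameters and $u\in l^2$, we put
\begin{gather*}
U=\sum_ju_{\tilde c_j}(\cdot-\tilde x_j),\qquad w=u-U,\qquad \cE=\cE(u,U),\\
\nu=\|e^{a\eps(n-\tilde x_2)}w\|+\|e^{-a\eps(n-\tilde x_1)}w\|+e^{-a\eps D/2}.
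\end{gather*}

\begin{lemma}
\label{lem:step}
There are $C_0,\gamma_0>0$ such that the following holds for every $L\ge1$ and
$\eps<\eps_0(L)$. Suppose that a solution and some admissible parameters satisfy
$\|w\|+\nu\le\eps^4$ at time $t_0$. Then at time $t_0+L\eps^{-3}$ there are
parameters $(\tilde c_j',\tilde x_j')$ for which $\nu'\le C_0e^{-\gamma_0L}\nu$ and
$$|\sqrt{\cE'}-\sqrt{\cE}|+\eps^{-\frac12}|\tilde c_j'-\tilde c_j|
+\eps^{\frac52}|\tilde x_j'-\tilde x_j-\tilde c_jL\eps^{-3}|\le C_L\nu.$$
At intermediate times, the parameters
$(\tilde c_j,\tilde x_j+\tilde c_j(t-t_0))$ give $\nu(t)\le C_L\nu$.
\end{lemma}
\begin{proof}
Let the two waves in $U$ move freely, and denote their $r$-components by
$\tilde r_1$ and $\tilde r_2$. Then $\|\dot U\|_{l^\infty}\lesssim\eps^3$, and
$U$ solves \eqref{eq:FPU} up to an error $O(e^{-a\eps D})$. Note that
$\eps^{-3}e^{-a\eps D}\le\eps\nu$. By \eqref{eq:rel} and Gronwall's inequality,
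$\|w(t)\|\le C_L(\|w(t_0)\|+\nu)\le C_L\eps^4$ on the whole interval.

The function $w=(\rho,\pi)$ solves the Toda equation linearized at the second
soliton, with a source $J(f,0)$ such that
$|f|\lesssim(\eps^4+|\rho|)|\rho|+|\tilde r_1|$. In the weighted norm of the
second soliton, $\tilde r_1$ is $O(e^{-a\eps D})$. By Duhamel's formula and the
first bound of Lemma \ref{lem:decay}, $w$ differs in this norm by at most
$C_L\eps\nu$ from the homogeneous solution with the same initial value. By
reflection, the same holds for the first soliton. In particular
$\nu(t)\le C_L\nu$.

At the final time decompose the two homogeneous solutions by Lemma
\ref{lem:decay}, with coefficients $\lambda_j$ and $\lambda_j'$. Add
$\lambda_j'$ to the speed of the $j$-th wave and subtract $\lambda_j$ from its
position. By Claim \ref{cl:size}, this changes the wave by
\begin{equation}
\label{eq:tangent}
\lambda_j\pd_xu^0_{\tilde c_j}+\lambda_j'\pd_cu^0_{\tilde c_j}
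+O\big(C_L(\eps^2+\eps^{-3/2}\nu)\nu\big),
\end{equation}
both in $l^2$ and in its own weighted norm. In the weighted norm of the other
wave the change is $O(e^{-a\eps D})$. The distance between the waves has
increased by at least $\eps^{-3}$. Hence $\nu'\le(Ce^{-\gamma L}+C_L\eps)\nu$,
which gives the bound on $\nu'$.

Finally, $\dot U$ is localized near the two waves, so \eqref{eq:rel} yields
$|\dot{\cE}|\lesssim(\eps^3\nu(t)+e^{-a\eps D})\sqrt{\cE}$. Thus $\sqrt{\cE}$
varies by at most $C_L\nu$ over the interval. By \eqref{eq:tangent} and
Lipschitz continuity in $U$, the change of parameters alters it by at most
$C_L\nu$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1} in case \textup{(C)}]
Existence and uniqueness have already been proved. At time $T_1$ take the
parameters $(c_j,\,c_jT_1+x_0+\delta_j)$. Then $w=v_*$ and
$\|w\|+\nu\lesssim h\le\eps^{11/2}$. Fix $L_0$ with
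$C_0e^{-\gamma_0L_0}\le\frac12$. Apply Lemma \ref{lem:step} once with a large
number $L$, to be chosen below, and then repeatedly with $L_0$. Let $w_i$,
$\nu_i$ and $\cE_i$ be the values after $i$ steps. For $i\ge1$,
\begin{equation}
\label{eq:iter}
\nu_i\le C2^{-i}e^{-\gamma_0L}h,\qquad \sqrt{\cE_1}\le C_Lh,\qquad
|\sqrt{\cE_{i+1}}-\sqrt{\cE_i}|\le C\nu_i,
\end{equation}
where $C$ is independent of $L$. These bounds keep the hypotheses of Lemma
\ref{lem:step} valid at every step.

The speeds converge to limits $c_j^+=c_j+O(C_L\eps^{2m})$, the corrections of
the positions are summable, and $\nu(t)\to0$. This proves \eqref{eq:out}. In the
identity $H(u)=H(U)+\la H'(U),w\ra+\cE$, the first term on the right tends to
$\sum_jH(u_{c_j^+})$ and the second tends to $0$. Hence $\Delta=\lim_i\cE_i$.

It remains to bound $\cE_1$ from below. Let $\mathcal T(t)$ be the span of the
four vectors $\pd_xu^0_{c_j}$ and $\pd_cu^0_{c_j}$, centered at
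$c_jt+x_0+\delta_j$. After rescaling, their $r$-components converge to nonzero
multiples of $\varphi_j'$ and of the even function $\pd_{k_j}\varphi_j$. The
function $(P_j\circ\varphi_j)'$ is odd. Its class modulo $\varphi_j'$ is nonzero
and independent of $\eps$. Since the two waves are far apart, Lemma
\ref{lem:defect} gives
\begin{equation}
\label{eq:far}
\dist(v_*,\mathcal T(T_1))\ge\gamma h.
\end{equation}

Let $T_2=T_1+L\eps^{-3}$, and let $u^0$ be the $2$-soliton \eqref{eq:tau}. On
$[T_1,T_2]$ we have $\|U-u^0\|_{l^\infty}\lesssim\eps^4$ and $\|w\|\le C_Lh$.
Thus $w$ solves \eqref{eq:lin} with a source of norm at most $C_L\eps^4h$.
Together with \eqref{eq:tangent}, this gives
$$v_*=S(T_1,T_2)(w_1+Y)+O(C_L\eps h),\qquad Y\in\mathcal T(T_2),\quad
\|Y\|\le C_Lh.$$
The functions $\pd_xu^0_{c_j}$ and $\pd_cu^0_{c_j}-(t-T_2)\pd_xu^0_{c_j}$ solve
the Toda equation linearized at the $j$-th soliton. By Lemma \ref{lem:toda}(2),
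they solve \eqref{eq:lin} on $[T_1,T_2]$ up to negligible errors. So the
distance from $S(T_1,T_2)Y$ to $\mathcal T(T_1)$ is negligible. Now
\eqref{eq:far} and Theorem \ref{thm:lin} imply
$\gamma h\le CL^4\|w_1\|+C_L\eps h$. For small $\eps$ we deduce from
\eqref{eq:iter} that
$$\big(C^{-1}L^{-4}-Ce^{-\gamma_0L}\big)h\le\sqrt\Delta\le C_Lh,$$
with $C$ independent of $L$. Fixing $L$ large proves \eqref{eq:lossC}.
\end{proof}

\section{Linear estimates around Toda solitons}
\label{sec:backlund}
We first recall the B\"acklund transformation in the form given by the
Kac--van Moerbeke lattice \cite{KvM,To}. Let $(r,p)=u[\tau]$ solve the Toda
lattice. Let $\psi$ be a nowhere vanishing solution of
\begin{equation}
\label{eq:Lax}
\psi_{n+1}+e^{r_n}\psi_{n-1}=(\mu+p_{n+1})\psi_n,\qquad
\dot\psi_n=e^{r_n}\psi_{n-1}-\tfrac\mu2\psi_n.
\end{equation}
Then $\xi_n=\psi_n/\psi_{n-1}$ and $\eta_n=e^{r_n}/\xi_n$ satisfy
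\begin{equation}
\label{eq:KvM}
\dot\xi_n=\xi_n(\eta_n-\eta_{n-1}),\qquad \dot\eta_n=\eta_n(\xi_{n+1}-\xi_n).
\end{equation}
By differentiation, each of the two maps
\begin{equation}
\label{eq:Miura}
(e^{r_n},p_n)=(\xi_n\eta_n,\ \xi_n+\eta_{n-1}-\mu),\qquad
(e^{r_n'},p_n')=(\xi_{n+1}\eta_n,\ \xi_n+\eta_n-\mu)
\end{equation}
sends solutions of \eqref{eq:KvM} to solutions of the Toda lattice. The first
returns $u[\tau]$, and the second gives $u'=u[\tau|\psi|]$. If $\tilde\psi$
solves \eqref{eq:Lax} with a parameter $\tilde\mu$, then
$\tilde\psi_{n+1}-\xi_{n+1}\tilde\psi_n$ solves \eqref{eq:Lax} for $u'$ and
$\tilde\mu$.

Let $\theta_j=\kappa_j(n-c_jt-y_j)$ with $y_j\in\R$. Starting from the zero
solution, the choice $\psi_n=(\sgn c_1)^n\cosh\theta_1$ and $\mu=z_1+z_1^{-1}$
produces a soliton of speed $c_1$. The corresponding $\xi_n$ lies between $z_1$
and $z_1^{-1}$. Hence $z_2^{\pm1}-\xi_{n+1}$ have constant signs. Their absolute
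values are $\asymp\eps$ in case (O) and $\asymp1$ in case (C). It follows that
$$\psi^{(2)}_n=|z_2-\xi_{n+1}|e^{\theta_2}+|z_2^{-1}-\xi_{n+1}|e^{-\theta_2}$$
is a positive solution of \eqref{eq:Lax} for this soliton. It produces the
$2$-soliton with
$$\tau=2\psi^{(2)}\cosh\theta_1
=\sum_{s_1,s_2=\pm1}|z_2^{s_2}-z_1^{s_1}|e^{s_1\theta_1+s_2\theta_2}.$$
For suitable $y_j$, this is \eqref{eq:tau} up to an exponential factor that does
not affect $u[\tau]$.

Consider either this second step, or the step from zero to a right-moving
soliton. After multiplying $\psi$ by a constant, we have
\begin{equation}
\label{eq:psi}
\psi_n\asymp\cosh\kappa(n-x(t)),\qquad \xi_n,\eta_n=1+O(\eps),
\end{equation}
where $\kappa$ and $x(t)$ belong to the added soliton. The second estimate holds
because $\psi$ is a ratio of positive sums of exponentials with exponents
$O(\eps)$. The next lemma is the lattice counterpart of the isomorphisms in
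\cite[Section 6]{Mi3}.

\begin{lemma}
\label{lem:BT}
In either of these steps there are a vector $w_*(t)$, a linear functional
$\ell(t)$ and an operator $\cB(t):\ker\ell(t)\to l^2$ with the following
properties.
\begin{enumerate}
\item The vector $w_*$ solves the equation linearized at $u'$, and $\ell$ is
conserved by that equation. Moreover $\|w_*\|\asymp\eps^{1/2}$ and
$\|\ell\|\asymp\eps^{-1/2}$.
\item The operator $\cB$ maps solutions in $\ker\ell$ to solutions of the
equation linearized at $u$, and $\ker\cB=\R w_*$.
\item The operator $\cB$ has a right inverse $\cB^\dagger$. Both are bounded,
uniformly in $\eps$ and $t$, for the norm $\|\cdot\|$ and for the norm
$\|e^{a\eps n}\cdot\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\zeta=(\alpha,\beta)$ denote a variation of $(\log\xi,\log\eta)$. The
linearization of \eqref{eq:KvM} is
\begin{equation}
\label{eq:LKvM}
\dot\alpha_n=\eta_n\beta_n-\eta_{n-1}\beta_{n-1},\qquad
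\dot\beta_n=\xi_{n+1}\alpha_{n+1}-\xi_n\alpha_n.
\end{equation}
By \eqref{eq:Miura}, the operators
$$M\zeta=(\alpha_n+\beta_n,\ \xi_n\alpha_n+\eta_{n-1}\beta_{n-1}),\qquad
M'\zeta=(\alpha_{n+1}+\beta_n,\ \xi_n\alpha_n+\eta_n\beta_n)$$
map its solutions to solutions of the equations linearized at $u$ and at $u'$.
When $\xi=\eta=1$, the components of $M\zeta$ and $M'\zeta$ agree up to order and
a shift. Hence, by \eqref{eq:psi},
\begin{equation}
\label{eq:MM}
\|M\zeta\|+\eps\|\zeta\|\asymp\|M'\zeta\|+\eps\|\zeta\|.
\end{equation}

Put $g_n=\tau_n/(\tau_{n-1}\psi_n\psi_{n-1})$, where $u=u[\tau]$. By
\eqref{eq:Lax} and \eqref{eq:psi},
\begin{equation}
\label{eq:g}
\xi_ng_n=\eta_{n-1}g_{n-1},\qquad \dot g_n=(\xi_n-\eta_n)g_n,\qquad
g_n\asymp\sech^2\kappa(n-x(t)).
\end{equation}
Let $n_0$ be the integer part of $x(t)$. Then
$g_i/g_j\lesssim e^{-2\kappa|i-j|}$ whenever $j$ lies between $n_0$ and $i$.

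The equation $M\zeta=w=(\rho,\pi)$ is equivalent to $\alpha=\rho-\beta$ and
$$\frac{\beta_n}{g_n}-\frac{\beta_{n-1}}{g_{n-1}}
=\frac{\xi_n\rho_n-\pi_n}{\xi_ng_n}.$$
Thus $\ker M$ is spanned by $\zeta_*=(-g,g)$, which solves \eqref{eq:LKvM} by
\eqref{eq:g}. Summing outwards from $\beta_{n_0}=0$ defines a right inverse
$M^\dagger$. Young's inequality gives $\eps\|M^\dagger w\|\lesssim\|w\|$.

The equation $M'\zeta=w$ is equivalent to $\beta_n=\rho_n-\alpha_{n+1}$ and
$$\xi_ng_n\alpha_n-\xi_{n+1}g_{n+1}\alpha_{n+1}=g_n(\pi_n-\eta_n\rho_n).$$
It has at most one solution in $l^2$, and solvability requires that
$$\ell(w):=\sum_ng_n(\pi_n-\eta_n\rho_n)$$
vanish. If $\ell(w)=0$, we sum from $+\infty$ when $n>n_0$ and from $-\infty$
when $n\le n_0$. This yields a solution with $\eps\|\zeta\|\lesssim\|w\|$.

Set $\cB=M(M')^{-1}$, $\cB^\dagger=M'M^\dagger$ and $w_*=M'\zeta_*$. The bounds
in $l^2$ follow from \eqref{eq:MM}, and so does
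$\|w_*\|\asymp\eps\|\zeta_*\|\asymp\eps^{1/2}$. The same estimates hold with the
weight $e^{a\eps n}$, because $a\eps\le\kappa$. The size of $\ell$ follows from
\eqref{eq:g}. Along a solution of the equation linearized at $u'$,
$$\frac{d}{dt}\ell(w)=\sum_n(\dot g_n+\eta_ng_n-\eta_{n-1}g_{n-1})\pi_n
+\sum_n\big(e^{r_n'}(g_n-g_{n+1})-\pd_t(\eta_ng_n)\big)\rho_n.$$
Both coefficients vanish, by \eqref{eq:KvM}, \eqref{eq:Miura} and \eqref{eq:g}.
Finally, a solution in $\ker\ell$ equals $M'\zeta$ at one time. If $\zeta$
evolves by \eqref{eq:LKvM}, the equality persists by uniqueness. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lin}]
Suppose that the flow linearized at $u$ is bounded by $C(1+\eps^3|t-s|)^j$. We
claim that the flow $S'$ linearized at $u'$ is bounded by
$C(1+\eps^3|t-s|)^{j+2}$.

Decompose $l^2$ orthogonally according to the invariant subspaces
$\R w_*(t)\subset\ker\ell(t)\subset l^2$. Then $S'$ is block triangular, and each
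of its three diagonal blocks is an evolution. By Lemma \ref{lem:BT}(1), the first
and the last are uniformly bounded. The operator $\cB$ conjugates the middle one
to the flow linearized at $u$, with uniform bounds.

Since $|\dot r'|\lesssim\eps^3$, \eqref{eq:crude} with $\alpha=0$ shows that
$S'(t,s)$ is uniformly bounded for $\eps^3|t-s|\le1$. In general, write $S'(t,s)$
as a product of $K\le1+\eps^3|t-s|$ such operators and expand it in blocks. A
nonzero term contains at most two off-diagonal factors. So there are $O(K^2)$
terms, each of norm $O(K^j)$, which proves the claim.

The free flow is unitary. Hence the exponent $2$ works for a right-moving
soliton, and by reflection for a left-moving one. The second step gives the
exponent $4$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:decay}]
The first bound follows from \eqref{eq:crude} with $\alpha=a\eps$. Apply Lemma
\ref{lem:BT} to the step from zero to $u_c^0$, with
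$\psi=\cosh\kappa(n-x(t))$. To leading order we have $g=\sech^2\kappa x$,
$u_c^0=(1,-1)\kappa^2\sech^2\kappa x$ and $\pd_c=3\kappa^{-1}\pd_\kappa$. Hence
$$\ell(\pd_cu^0_c)=-\frac{6+o(1)}\kappa\int_\R\sech^2\kappa x\;
\pd_\kappa(\kappa^2\sech^2\kappa x)\,dx=-\frac{12+o(1)}\kappa.$$
The function $Y=(\pd_cu_c^0-t\pd_xu_c^0)(\cdot-x(t))$ solves \eqref{eq:lin}. Put
$\lambda'=\ell(w)/\ell(Y)$. By \eqref{eq:g},
$|\lambda'|\lesssim\eps^{1/2}\|w(0)\|_0$.

Now $\cB(w-\lambda'Y)$ is a free wave. By \eqref{eq:free} and Lemma
\ref{lem:BT}(3), $\tilde w=\cB^\dagger\cB(w-\lambda'Y)$ satisfies the stated
decay estimate. The remainder $w-\lambda'Y-\tilde w$ lies in $\ker\cB$. This
kernel is spanned by $\pd_xu_c^0$, since translating $(\xi,\eta)$ translates the
soliton and leaves the zero solution unchanged. The bound on $\lambda$ follows
from $\|w(t)\|_t\le C_L\|w(0)\|_0$ and
$\|\pd_xu_c^0(\cdot-x(t))\|_t\asymp\eps^{5/2}$.
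\end{proof}

\appendix
\section{Size of $u_c-u_c^0$}
\begin{claim}
\label{cl:size}
Let $c=\pm(1+\eps^2/6)$ with $\eps$ small. For $i+j\le2$ and $l\le3$,
$$\eps^2|\pd_x^i\pd_c^ju_c|+|\pd_x^i\pd_c^j(u_c-u_c^0)|
\lesssim\eps^{4+i-2j}e^{-\eps|x|},\qquad
|\pd_x^l(u_c-u_c^0)|\lesssim\eps^{2m-2+l}e^{-\eps|x|}.$$
\end{claim}
\begin{proof}
The first estimate follows from (P1), applied to $V$ and to $V_0$. For the second
we use the fixed point equation of \cite{FP1}. Let
$\Lambda(\xi)=4\xi^{-2}\sin^2(\xi/2)$. The profile $f=\eps^{-2}r_c(\cdot/\eps)$
satisfies
$$f=K_\eps\big\{\eps^{-4}(V'(\eps^2f)-\eps^2f)\big\},$$
where $K_\eps$ is the Fourier multiplier with symbol
$\eps^2\Lambda(\eps\xi)/(c^2-\Lambda(\eps\xi))$.

On the strip $|\operatorname{Im}\xi|\le1$, this symbol converges uniformly to
$12/(4+\xi^2)$. Indeed, Taylor's formula gives convergence on compact sets, and
$|c^2-\Lambda(\eps\xi)|\gtrsim\min(1,\eps^2|\xi|^2)$ for large $|\xi|$. Therefore
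$K_\eps\to K_0=12(4-\pd_y^2)^{-1}$ in operator norm on the space $\mathcal X$ of
even functions $g$ with $g\cosh y\in H^4$.

Subtracting the equations for $V$ and $V_0$, we obtain
$$(I-K_\eps q_\eps)(f-f^0)=K_\eps\{\eps^{-4}W(\eps^2f)\}=O(\eps^{2m-4})
\quad\text{in $\mathcal X$,}$$
where $q_\eps\to\sech^2y$ in $H^4$ by (P1). The operator $K_0\sech^2y$ is compact
on $\mathcal X$. The decaying solutions of $-g''+4g-12g\sech^2y=0$ are the
multiples of the odd function $(\sech^2y)'$. So $I-K_0\sech^2y$ is invertible on
$\mathcal X$, and $\|f-f^0\|_{\mathcal X}\lesssim\eps^{2m-4}$. The Sobolev
embedding and the formula for $p_c$ in (P1) complete the proof.
\end{proof}

\section{Nonconservation of $\int\varphi^m$}
\begin{claim}
\label{cl:Theta}
For all $0<k_1<k_2$ and every integer $m\ge3$, the function $\Theta$ is not
constant.
\end{claim}
\begin{proof}
By scaling we may take $k_2=1$ and $k_1=k\in(0,1)$. We translate $y$ so that
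$A_0^{-1}f_2=e^{-2y}$. Then $f_1=\delta e^{-2ky}$, where $\delta\to0$ as
$s\to\infty$. Write $\mathsf s=\sech^2y$ and $\mathsf t=\tanh y$. By
\eqref{eq:kdv},
$$\varphi=\mathsf s+\pd_y^2\log(1+f_1G),\qquad
G=\frac{1+A_0e^{-2y}}{1+e^{-2y}}=\frac{1+k^2+2k\mathsf t}{(1+k)^2}.$$
Let $\tilde\varphi=\pd_y^2\log(1+A_0f_1)$, which is a translate of $\varphi_1$.
Since $G-A_0=(1-A_0)/(1+e^{-2y})$,
$$|\varphi^m-\mathsf s^m-\tilde\varphi^m|
\lesssim|\varphi-\mathsf s-\tilde\varphi|+\mathsf s\tilde\varphi
\lesssim\delta e^{-2ky}\min(1,e^{2y}).$$
The right-hand side is integrable in $y$. Put $n=m-1$ and
$\Theta_\infty=\int(\mathsf s^m+\tilde\varphi^m)$, which does not depend on $s$.
Dominated convergence and the identity
$(e^{-2ky}G)'=-2k(1+k)^{-2}(k+\mathsf t)^2e^{-2ky}$ give
$$\lim_{s\to\infty}\frac{\Theta(s)-\Theta_\infty}\delta
=m\int\mathsf s^n(e^{-2ky}G)''\,dy
=-\frac{4mnk}{(1+k)^2}\int\mathsf s^n\mathsf t(k+\mathsf t)^2e^{-2ky}\,dy.$$

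Let $I_n=\int\mathsf s^ne^{-2ky}dy>0$. Integration by parts yields
$$\int\mathsf s^n\mathsf t\,e^{-2ky}dy=-\frac knI_n,\qquad
I_{n+1}=\frac{2(n^2-k^2)}{n(2n+1)}I_n.$$
Since $\mathsf t(k+\mathsf t)^2=(1+k^2)\mathsf t+2k-2k\mathsf s-\mathsf s\mathsf t$,
$$\int\mathsf s^n\mathsf t(k+\mathsf t)^2e^{-2ky}dy
=\frac{k(1-k^2)(n-1)}{n(n+1)}I_n.$$
The limit therefore equals $-4(m-2)k^2\frac{1-k}{1+k}I_{m-1}$, which is not zero.
\end{proof}

\end{document}
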